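\documentclass[12pt]{article}
\usepackage{latexsym, amssymb, amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pos}{\operatorname{Pos}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\pf}{\noindent{\sl Proof. }}
\newcommand{\eop}{\hfill$\Box$\vskip 6pt}

\begin{document}
\title{\textbf{Regular components of spaces of stable maps\\ to rationally connected varieties}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper we decide, up to an additive constant, for which genera a rationally connected variety of dimension at least four is swept out by an unobstructed family of curves of a given class. We also compute the number of moduli of the families that we construct. The ground field is $\mathbb C$.

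Let $Y$ be a smooth projective variety of dimension $n$ and let $\beta\in H_2(Y,\mathbb Z)$. We write $\cM_g(Y,\beta)$ for the stack of maps $f:C\to Y$ of class $\beta$ from smooth curves of genus $g$, and $\pi:\cM_g(Y,\beta)\to\cM_g$ for the forgetful map. Every component has dimension at least
$$\chi(g,Y,\beta)=-K_Y\cdot\beta-(n-3)(g-1).$$
The first two notions below are those of Sernesi [Se] and Farkas [Fa].
\vskip 4pt
\noindent\textbf{Definition.} A component $V$ is {\sl regular} when it is generically smooth of dimension $\chi(g,Y,\beta)$. It has the {\sl expected number of moduli} when $\dim\pi(V)=\min(3g-3,\ \chi(g,Y,\beta)-\dim\mathrm{Aut}(Y))$. It is {\sl covering} when its curves sweep out a dense subset of $Y$.
\vskip 4pt

The inequality $\chi\geq 0$ is far from sufficient for the existence of a regular component. For instance, an unobstructed curve in $\PP^1\times\PP^r$ has an unobstructed projection to $\PP^r$, which gives a second inequality. We show that all such constraints are accounted for by the Harder--Narasimhan filtration of $T_Y$.

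For $\beta$ in the interior of the movable cone of curves, let $\mu_1(\beta)\geq\dots\geq\mu_n(\beta)$ be the Harder--Narasimhan slopes of $T_Y$ with respect to $\beta$, each repeated as often as the rank of its graded piece. We set
$$\kappa(\beta,\theta):=\sum_{i=1}^n\max\bigl(0,\ \theta-\mu_i(\beta)\bigr).$$
Let $\Pos(Y)$ be the cone of those $\beta$ for which $\mu_n(\beta)>0$. It is open and convex. If $Y$ is rationally connected it is nonempty, since its closure contains the very free rational curves. If $Y$ is Fano it is the entire interior of the movable cone (cf. [Ou], [JLR, Section 2]). We call $\beta$ {\sl algebraic} if it is an integral combination of classes of curves. Here is the main result.

\begin{thm}
Let $Y$ be a smooth projective rationally connected variety of dimension $n\geq4$.

{\rm(i)} Let $\cK$ be the cone over a compact subset of $\Pos(Y)$. There is a constant $c=c(Y,\cK)$ with the following property. If $\beta\in\cK$ is algebraic and the integers $g\geq c$, $t\geq0$ satisfy
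\begin{equation}\label{main}
\kappa(\beta,g-1+t)\leq 3g-3+t-c,
\end{equation}
then $\cM_g(Y,\beta)$ has a regular covering component $V$ whose curves pass through $t$ general points of $Y$. A general point of $V$ is an embedding, and $\codim\pi(V)\leq\kappa(\beta,g-1)+c$.

{\rm(ii)} Conversely, let $\beta\in\Pos(Y)$ and $g\geq 2$, and let $V$ be any regular covering component whose curves pass through $t$ general points. Then $\kappa(\beta,g-1+t)\leq3g-3+t$ and $\codim\pi(V)\geq\kappa(\beta,g-1)$.
\end{thm}

Thus $\kappa(\beta,g-1)$ plays for an arbitrary target the role that minus the Brill--Noether number plays for $\PP^r$. For large $\beta\in\cK$, the largest genus of a regular covering component is
$$\min_Q\ \frac{c_1(Q)\cdot\beta}{\rk Q-3}+O(1),$$
where $Q$ runs over the torsion-free quotients of $T_Y$ of rank at least $4$. If $T_Y$ is $\beta$-semistable, (\ref{main}) reduces to $\chi(g,Y,\beta)\geq(n-1)t+c$, so the naive dimension count is correct up to a constant.

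When all the slopes lie on one side of $g$, we obtain the number of moduli exactly.

\begin{thm}
In Theorem 1(i) take $t=0$. After enlarging $c$, one can choose $V$ so that its general point $f:C\to Y$ satisfies the following.

{\rm(i)} If $\mu_n(\beta)\geq g+c$, then $H^1(C,f^*T_Y)=0$, and $V$ dominates $\cM_g$.

{\rm(ii)} If $\mu_1(\beta)\leq g-c$, then $H^0(Y,T_Y)\to H^0(C,f^*T_Y)$ is bijective.

\noindent In both cases $V$ has the expected number of moduli.
\end{thm}

The motivation in [Fa] was the relative position in $M_g$ of the Brill--Noether loci $M^r_{g,d}$ of curves carrying a $\mathfrak g^r_d$. Their expected codimension is $-\rho(g,r,d)=(r+1)(g-d+r)-g$. Taking for $Y$ a product of projective spaces, we find that any number of these loci meet transversally, almost until their codimensions exhaust the dimension of $M_g$.

\begin{thm}
Fix $\epsilon>0$ and positive integers $r_1,\dots,r_s$ with sum at least $4$. There is a constant $c$ with the following property. Suppose that $d_i\geq\epsilon g$ and $\rho_i:=\rho(g,r_i,d_i)\leq-c$ for all $i$, and that
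$$-\rho_1-\dots-\rho_s\leq3g-3-c.$$
Then some smooth curve $C$ of genus $g$ carries, for each $i$, a complete base point free $\mathfrak g^{r_i}_{d_i}$, very ample if $r_i\geq3$, such that in the deformation space of $C$ the corresponding branches of the loci $M^{r_i}_{g,d_i}$ are smooth of codimension $-\rho_i$ and meet transversally.
\end{thm}

Most earlier work concerns $Y=\PP^r$. Sernesi [Se] found regular components with the expected number of moduli for $-\rho$ up to about $g/r$, and Lopez [Lo] up to about $(2-\frac6{r+3})g$. Pflueger [Pf] found components of the expected dimension for $-\rho\leq g-3$ (see also [Te]), and in an asymptotic range whose slope approaches $3$ as $r\to\infty$. The survey [Vo] describes these results. Interpolation in $\PP^r$ for $\rho\geq0$ was settled by Larson and Vogt [LV].

For $Y=\PP^1\times\PP^r$ and $\beta=(k,d)$, Farkas [Fa] produced regular components when $\rho(g,r,d)<0$ and $(2-\rho(g,r,d))r+2\leq k\leq(g+2)/2$. In that range the two expected codimensions add up to less than $g$. His theorem allows $k$ to be small compared with $g$, so it is not contained in ours. For other special targets see Ran [Ra] and Cela--Lian [CL]. On arbitrary rationally connected varieties the available unobstructed families were those of free curves ([Ko], [JLR]), which have general moduli. The relevance of the Harder--Narasimhan filtration of $T_Y$ to the failure of freeness was shown by Lehmann, Riedl and Tanimoto [LRT].

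Our curves may have $\chi$ bounded while $g\to\infty$. They cannot be obtained by smoothing many nodes independently, since each such node contributes a parameter. We proceed instead as follows. In Section 3 we find a curve $B\subseteq Y$ of bounded genus and large degree whose normal bundle has the best slopes that $T_Y$ allows. Here we use the Frobenius construction of free curves from [JLR], and the Grauert--M\"ulich method as in [LRT]. In Section 4 we degenerate $Y$ to the total space of a vector bundle on $B$. In it we write down a {\sl smooth} curve, a fibre product of spectral curves, with exactly the required ratio of genus to degree. Suitable cyclic \'etale covers of this curve have obstruction spaces of bounded dimension, and a bounded number of nodes then removes the obstructions.

\section{Slopes, immersions and smoothings}

From now on $Y$ is as in Theorem 1. We collect the facts about slopes and deformations that will be needed.

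The movable cone is dual to the cone of pseudo-effective divisors [BDPP]. Let $\beta$ lie in its interior. Every torsion-free sheaf has a Harder--Narasimhan filtration with respect to $\beta$, which can be refined to a filtration with stable torsion-free quotients. Reflexive tensor products of semistable sheaves are semistable. For these facts see [GKP]. It follows that
\begin{equation}\label{kappa}
\kappa(\beta,\theta)=\max_Q\ \bigl(\theta\rk Q-c_1(Q)\cdot\beta\bigr),
\end{equation}
where $Q$ runs over the torsion-free quotients of $T_Y$, including $0$. It also follows that an invertible subsheaf $L\subseteq\bigwedge^sT_Y\otimes S^a\Omega_Y$ satisfies
\begin{equation}\label{tensor}
L\cdot\beta\leq\mu_1+\dots+\mu_s-a\mu_n.
\end{equation}

If $E'\subseteq E\subseteq\cO_Y(H)^{\oplus N}$, then $\rk(E')H-c_1(E')$ is effective. Hence, if $\beta$ varies in a compact subset of the interior of the movable cone, the subsheaves $E'\subseteq E$ with $c_1(E')\cdot\beta$ bounded below have finitely many first Chern classes. Consequently stability is an open condition on $\beta$, and $\Pos(Y)$ is open and convex. Moreover, on the cone over a compact subset, finitely many $Q$ suffice in (\ref{kappa}), and $\kappa$, $\mu_1$, $\mu_n$ are Lipschitz.

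All curves are projective and connected, and all nodal curves have smooth components. An {\sl immersion} is an unramified map $f:X\to W$ from a nodal curve to a smooth variety. Its normal sheaf $N_f$ is locally free. For a component $X_i$, the bundle $N_f|_{X_i}$ is obtained from $N_{f|X_i}$ by allowing a simple pole at each node, in the direction of the other branch (cf. [GHS, Section 2]). If $H^1(N_f)=0$, then the deformation space of $f$ is smooth of the expected dimension, and $f$ extends to the nearby fibres of any smooth family containing $W$.

We call a vector bundle $E$ on $X$ {\sl $a$-flexible} if $H^1(E\otimes\mathcal I_Z)=0$ for every subscheme $Z$ of length at most $a$. This condition is open in families. On a smooth curve of genus $g$ it holds if $\mu_{\min}(E)>2g-2+a$.

If $N_f$ is $1$-flexible, then each node is smoothed by some first-order deformation, so a general deformation of $f$ has smooth source. Suppose that the source is smooth and $H^1(N_f(-D))=0$ for an effective divisor $D$. Then evaluation at the points of $D$ is a smooth map on the space of pointed deformations. At points of multiplicity two in $D$ one may include the tangent direction, a point of the bundle of lines $\PP(T_W)$. In particular, if $N_f$ is $2$-flexible and $\dim W\geq3$, a general deformation of $f$ is an embedding of a smooth curve, and it avoids any given subset of codimension two in $W$ or in $\PP(T_W)$.

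\begin{prop}\label{glue}
Let $E$ be a vector bundle on a nodal curve $X=X_1\cup\dots\cup X_k$, and put $\Delta_i=X_i\cap(X_1\cup\dots\cup X_{i-1})$. If every $E|_{X_i}(-\Delta_i)$ is $a$-flexible, then so is $E$.
\end{prop}
\pf A subscheme $Z$ of length at most $a$ lies in an effective Cartier divisor $D$ of degree at most $a$ on each component: at a node $xy=0$ where $Z$ has length $j$, use $x^j+y^j$. The bundle $E(-D)$ has a filtration with quotients $E(-D)|_{X_i}(-\Delta_i)$. So $H^1(E(-D))=0$, and this group surjects onto $H^1(E\otimes\mathcal I_Z)$.\eop

\begin{prop}\label{poles}
Let $E$ be a bundle of rank $r$ on a smooth curve $C$, with $h^1(E)\leq b$. Allowing simple poles at $b+(r+1)a$ or more general points, in general directions, produces an $a$-flexible bundle.
\end{prop}
\pf Consider the pairs $(Z,[\omega])$, with $Z$ effective of degree $a$ and $0\neq\omega\in H^0(E^\vee\otimes K_C(Z))$. They form a variety of dimension less than $a+b+ra$. A pole at $p$ in the direction $v$ retains only the pairs for which $\omega(p)$ annihilates $v$. For general $(p,v)$ this closed condition lowers the dimension of every component. In the end no pair is left, and we apply Serre duality.\eop

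\begin{prop}\label{limit}
Let $E$ be a vector bundle on a one-parameter smoothing $\mathcal X$ of a nodal curve $X=\bigcup X_i$. A subbundle $E'$ on the geometric generic fibre has limits $E'_i\subseteq E|_{X_i}$, which are subbundles of the same rank, and
$$\deg E'\leq\sum\deg E'_i-\nu,$$
where $\nu$ is the number of nodes at which the two limits have different fibres. In particular the minimal slope of $E$ on the generic fibre is at least $\sum\mu_{\min}(E|_{X_i})$.
\end{prop}
\pf After a base change, $E'$ is a rational section of a Grassmann bundle over the normal surface $\mathcal X$. The closure of this section has connected fibres over $\mathcal X$. Its special fibre consists of one section over each $X_i$ and of vertical curves, with at least one vertical curve over each of the $\nu$ nodes. The tautological subbundle has negative degree on every vertical curve.\eop

Let $\Lambda\subseteq H_2(Y,\mathbb Z)$ be the group of algebraic classes. Its map to $N_1(Y)_{\mathbb R}$ has finite kernel. The next statement will absorb bounded errors in class and genus.

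\begin{prop}\label{finite}
For every finite set $S\subseteq\Lambda\oplus\mathbb Z$ there is $w\in\Lambda\oplus\mathbb Z$ such that each element of $w+S$ is the class and genus of a smooth curve in $Y$ with $2$-flexible normal bundle.
\end{prop}
\pf Let $\mathcal S$ be the set of pairs $(f_*[C],g(C))$, for maps $f$ from smooth curves with $\mu_{\min}(f^*T_Y)\geq2g(C)+1$. A general deformation of such a map is an embedding [Ko, II.1.8] with $2$-flexible normal bundle. It suffices to show that $\mathcal S$ is a semigroup generating the group $\Lambda\oplus\mathbb Z$.

Two such curves can be joined at a general point of $Y$. The union has $H^1(f^*T_Y)=0$, hence can be smoothed, and Proposition \ref{limit} shows that $\mathcal S$ is closed under addition.

Now let $h:Z\to Y$ be any nonconstant map from a smooth curve. Attach to it many very free rational curves, each of which gives an element of $\mathcal S$. A subcomb containing all but a bounded number of the teeth can be smoothed [Ko, IV.3.9 and II.7.9]. By Proposition \ref{limit} the smoothing gives an element of $\mathcal S$. So $(h_*[Z],g(Z))$ lies in the group generated by $\mathcal S$. Comparing double covers of genus $0$ and $1$ of a rational curve, we see that this group contains $(0,1)$ as well.\eop

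\section{Curves of bounded genus and large degree}

In this section we fix a rational class $\beta\in\Pos(Y)$. Let $F_\bullet$ be the Harder--Narasimhan filtration of $T_Y$, and write $\mu_i=\mu_i(\beta)$. We define $\lambda>\mu_{n-1}$ and a concave function $\Pi$ on $\{0,\dots,n-1\}$ by
$$\sum_{i=1}^{n-1}\max(0,\lambda-\mu_i)=\mu_n,\qquad\Pi(s)=\sum_{i=1}^s\max(\mu_i,\lambda).$$
Note that $\Pi(n-1)=-K_Y\cdot\beta$. The symbol $O(1)$ denotes a quantity bounded independently of $m$. Our goal is the following.

\begin{prop}\label{seed}
There are integers $g_0\geq2$ and $m_0\geq1$ such that, for every large multiple $m$ of $m_0$, there is a smooth curve $B\subseteq Y$ of genus $g_0$ and numerical class $m\beta$ with these properties.

{\rm(a)} The $F_j$ are subbundles of $T_Y$ along $B$, and each $(F_j/F_{j-1})|_B$ is semistable. The curve $B$ is nowhere tangent to an $F_j$ of corank at least $2$.

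{\rm(b)} Every subbundle of $N_B$ of rank $s$ has degree at most $m\Pi(s)+O(1)$. In particular $\mu_{\min}(N_B)\geq m\lambda-O(1)$.
\end{prop}

We need three preliminary steps. The first uses the variational description of movable classes due to Lehmann and Xiao [LX].

\begin{prop}\label{dense}
The classes of maps $h:Z\to Y$ from smooth curves of genus at least $2$ with $h^*T_Y$ ample span a set of rays whose closure contains $\Pos(Y)$.
\end{prop}
\pf Let $\alpha\in\Pos(Y)$. Choose $L$ of maximal volume in the compact set of pseudo-effective classes of degree $1$ on $\alpha$. After rescaling $\alpha$ and $L$ we have $\vol(L)=L\cdot\alpha=1$. For every smooth birational model $\phi:Y'\to Y$ and every big class $D$ on $Y'$ we then have
\begin{equation}\label{vol}
\vol(D)\leq\vol(\phi_*D)\leq(\phi_*D\cdot\alpha)^n.
\end{equation}
Fix an ample $H$ with $H-L$ ample and $T_Y(H)$ globally generated. Let $\epsilon>0$ be small. Fujita approximation [La, 11.4.4] gives a model $Y'$ and an ample $\mathbb Q$-divisor $A$ on it, with $\phi^*L-A$ pseudo-effective and $A^n\geq1-\epsilon^2$.

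We use the following estimate [BFJ, Corollary 3.4]. If $A$ and $\omega\pm D$ are nef, $\omega$ is big and $\omega-A$ is pseudo-effective, then
$$\vol(A\pm\epsilon D)\geq A^n\pm n\epsilon A^{n-1}\cdot D-c'\epsilon^2,$$
with $c'$ bounded in terms of $\omega^n$. Take $D$ nef on $Y'$ or on any higher model, with $\phi_*D\cdot\alpha=1$, and put $\omega=\phi^*H+D$. By (\ref{vol}) we have $\omega^n\leq(H\cdot\alpha+1)^n$ and $\vol(A\pm\epsilon D)\leq(1\pm\epsilon)^n$. By homogeneity we get, for every nef $D$ on such a model,
\begin{equation}\label{approx}
|A^{n-1}\cdot D-\phi_*D\cdot\alpha|\leq c''\epsilon\ \phi_*D\cdot\alpha,
\end{equation}
with $c''$ independent of $\epsilon$, of $D$ and of the model. Taking $D$ pulled back from $Y$, we see that $\phi_*(A^{n-1})\to\alpha$ as $\epsilon\to0$.

Let $Q'$ be a torsion-free quotient of $\phi^*T_Y$ of rank $q>0$. On a higher model it gives a locally free quotient $Q''$, and $c_1(Q'')+qH$ is nef. Applying (\ref{approx}) to this class and to $H$, we find
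$$A^{n-1}\cdot c_1(Q')\geq(1-c''\epsilon)\,q\,(\mu_n(\alpha)+H\cdot\alpha)-(1+c''\epsilon)\,q\,H\cdot\alpha>0$$
once $\epsilon$ is small. So $\phi^*T_Y$ has positive minimal slope for the polarization $A$. By the Mehta--Ramanathan theorem the same holds on a general complete intersection curve of high multiples of $A$, and there $\phi^*T_Y$ is ample [La, 6.4.15].\eop

The next statement is the construction of [JLR], with the class recorded.

\begin{prop}\label{frob}
Let $h:Z\to Y$ be as in Proposition \ref{dense}. There is $\epsilon>0$ such that for every large prime $p$ there is a smooth curve $C\subseteq Y$ of genus $g(Z)$ and numerical class $p\,h_*[Z]$, with $\mu_{\min}(T_Y|_C)\geq\epsilon p$.
\end{prop}
\pf Choose a rational $\epsilon>0$ such that the twist of $h^*T_Y$ by a $\mathbb Q$-divisor of degree $-\epsilon$ is ample. Spread out $h$, together with generators of the N\'eron--Severi group, over a finitely generated ring $R\subseteq\mathbb C$, so that this twist is ample on all fibres. For large $p$ there is a geometric fibre of characteristic $p$. There we precompose $h$ with the Frobenius morphism of degree $p$, and obtain a map $f$ with $\mu_{\min}(f^*T_Y)\geq\epsilon p$.

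Since $H^1(f^*T_Y)=0$, the stack of maps is smooth over $R$ at $f$. The open substack defined by the bound on $\mu_{\min}$ therefore has a nonempty generic fibre, and hence a complex point. A general deformation of this point is an embedding.\eop

Let $\varpi:P=\PP(T_Y)\to Y$ be the bundle of tangent lines. Given $u\geq1$, we fix a family of smooth complete intersection curves $\Gamma$ cut out by $n-1$ divisors in $|eH|$, with $H$ ample and $e$ sufficiently large and divisible. In particular these curves pass through $u$ general points with general tangent directions.

\begin{prop}\label{family}
Given $u$, there are $g_1\geq2$ and $m_1$ such that for every large multiple $m$ of $m_1$ the Hilbert scheme of $Y$ has an irreducible open subset $\cH$, parametrizing smooth curves $C$ of genus $g_1$ and numerical class $m\beta$, with these properties.

{\rm(i)} $\mu_{\min}(T_Y|_C)$ tends to infinity with $m$, uniformly on $\cH$.

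{\rm(ii)} The map from the variety of $u$-pointed curves of $\cH$ to $P^u$ is dominant, with geometrically irreducible generic fibre.
\end{prop}
\pf By Proposition \ref{dense} there is a basis $\{\beta_a\}$ of $N_1(Y)_{\mathbb Q}$, consisting of classes to which Proposition \ref{frob} applies, in which $\beta$ has positive coordinates. If $e$ and $m$ are sufficiently divisible, then $m\beta-[\Gamma]=\sum m_a\beta_a$ with even integers $m_a$ growing linearly in $m$.

Fix an even $\ell\geq h^1(N_\Gamma)+2n$. Each $m_a$ is a sum of $\ell$ primes, all at least $\sqrt m$. Indeed, subtract $\ell-3$ times a prime between $\sqrt m$ and $2\sqrt m$. By Vinogradov's theorem [Va, Chapter 3], the remaining odd number has $\gg m^2/\log^3m$ representations as a sum of three primes, and only $O(m^{3/2})$ of them involve a prime below $\sqrt m$.

For each prime that occurs take an irreducible open family of curves given by Proposition \ref{frob}. Attach a general member of each family to a general $\Gamma$ at a general point. The resulting comb is an embedded nodal curve of class $m\beta$, and its genus $g_1$ does not depend on $m$. Its normal bundle is $2$-flexible by Propositions \ref{glue} and \ref{poles}. Let $\cH$ be a small open subset of the unique component of the Hilbert scheme through it. Then (i) follows from Proposition \ref{limit}.

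Let $\mathcal D$ parametrize general combs with labelled teeth and with $u$ marked points on $\Gamma$. The handles through $u$ general tangent lines form an irreducible family. For a general handle, the choices of each tooth form an irreducible variety, by Bertini's theorem applied to the dominant map from the universal tooth to $Y$. So $K=\mathbb C(P^u)$ is algebraically closed in $\mathbb C(\mathcal D)$.

The variety $\mathcal D$ maps, over $P^u$, to the smooth irreducible variety $\mathcal U$ of $u$-pointed curves over the smooth locus of our component. The algebraic closure of $K$ in $\mathbb C(\mathcal U)$ consists of regular functions on the normal variety $\mathcal U_K$. It therefore embeds in $\mathbb C(\mathcal D)$, and so equals $K$. This proves (ii).\eop

We recall the descent principle behind the Grauert--M\"ulich theorem (cf. [HL, Section 3.1]). Let $v:\mathcal C\to W$ be a dominant map of smooth varieties with geometrically irreducible generic fibre, and let $E'$ be a subbundle of $v^*E$. If the differential $T_{\mathcal C/W}\to\sHom(E',v^*E/E')$ vanishes generically, then $E'$ is generically the pullback of a saturated subsheaf of $E$.

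We also use Butler's theorem [Bu, Corollary 1.3]. If $E$ is a bundle on a curve $C$ of genus $g\geq 1$ with $\mu_{\min}(E)\geq2g$, then $M_E:=\mathrm{Ker}(H^0(E)\otimes\cO_C\to E)$ has $\mu_{\min}(M_E)\geq-2$.
\vskip 6pt

\noindent{\sl Proof of Proposition \ref{seed}. } We fix constants that depend only on $n$:
$$\delta=2n^2,\quad t_0=4\delta+3,\quad d_0=n^2t_0,\quad k=2d_0+1,\quad t_1=t_0+k\delta.$$
Take $\cH$ from Proposition \ref{family} with $u=t_1+1$, and let $\mathcal C$ be its universal curve. We shrink $\cH$ whenever convenient.
\vskip 4pt

\noindent{\sl Step 1: a general $C\in\cH$ satisfies (b).} The bundle $N=N_C$ is the pullback of $\mathcal N=\varpi^*T_Y/\cO_P(-1)$ under the tangent lift $C\to P$. The restriction of $T_{\mathcal C/P}$ to $C$ is the subbundle $M'\subseteq H^0(N)\otimes\cO_C$ with fibre $H^0(N(-2p))$ at $p$.

Let $A$ be a line bundle of degree $2g_1+1$ on $C$. For $s_i\in H^0(A)$ and $\sigma\in H^0(N\otimes A^{-2})$, the formula
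$$p\mapsto\bigl(s_1(p)s_2-s_2(p)s_1\bigr)\bigl(s_3(p)s_4-s_4(p)s_3\bigr)\sigma$$
defines a section of $M'\otimes A^2$. At $p$ these sections span the image of $H^0(A(-p))^{\otimes2}\otimes H^0(N\otimes A^{-2})$. For large $m$ this image is all of $H^0(N(-2p))$, by the base point free pencil trick. Hence $\mu_{\min}(M')\geq-4g_1-2$.

Let $N'$ be a proper step of the Harder--Narasimhan filtration of $N$, of rank $s$, at which the slope drops by more than $4g_1+2$. There is no nonzero map $M'\to\sHom(N',N/N')$, so $N'$ descends to a saturated subsheaf $\mathcal N'\subseteq\mathcal N$. Write $\det\mathcal N'=\varpi^*L\otimes\cO_P(-a)$. Then $L$ embeds in $\varpi_*(\bigwedge^s\mathcal N\otimes\cO_P(a))$. As $1\leq s\leq n-2$, Bott's theorem shows that this sheaf vanishes for $a<0$, and is a direct summand of $\bigwedge^sT_Y\otimes S^a\Omega_Y$ for $a\geq0$.

The lift of a general $C$ avoids the singularities of $\mathcal N/\mathcal N'$, and $\cO_P(-1)$ pulls back to $T_C$. By (\ref{tensor}),
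$$\deg N'=mL\cdot\beta-a(2g_1-2)\leq m(\mu_1+\dots+\mu_s)\leq m\Pi(s).$$
Also $\deg N=m\Pi(n-1)+2g_1-2$. Between consecutive vertices of this kind the Harder--Narasimhan polygon is within $O(1)$ of a segment. Since $\Pi$ is concave, (b) follows.
\vskip 4pt

\noindent{\sl Step 2: subbundles of nearly maximal degree.} Refine $F_\bullet$ to a filtration with stable quotients, and let $G$ be one of them. We may assume that all its steps are subbundles along the curves of $\cH$. The {\sl excess} of a subbundle $G'\subseteq G|_C$ is $\deg G'-\rk(G')\mu(G|_C)$.

We have $T_{\mathcal C/Y}|_C=M_N$. By Butler's theorem, a step of the Harder--Narasimhan filtration of $G|_C$ at which the slope drops by more than $2$ would descend to $Y$ and destabilize $G$. So there is no such step, and all subbundles of $G|_C$ have excess at most $\delta$. Call a proper nonzero subbundle {\sl large} if its excess is at least $-\delta$. For large $G',G''$ we have $\mu_{\min}(G')\geq\mu(G|_C)-2\delta$ and $\mu_{\max}(G|_C/G'')\leq\mu(G|_C)+2\delta$. Thus for any divisor $D'$ of degree $t_0$,
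\begin{equation}\label{neg}
\mu_{\max}\bigl(\sHom(G',G|_C/G'')(-D')\bigr)\leq-3.
\end{equation}

Fix general points $y_1,\dots,y_{t_1}\in Y$, and let $\cH_y\subseteq\cH$ be the family of curves through them. It is smooth and irreducible, and its universal curve dominates $Y$ with geometrically irreducible generic fibre. A {\sl marking} is a choice of $t_0$ of these points, together with subspaces of a common dimension in the fibres of $G$ at them.
\vskip 4pt

\noindent\textbf{Claim.} Let $m$ be large. For every marking, a general $C\in\cH_y$ has no large subbundle with the marked fibres.
\vskip 4pt

Suppose that it has one, say $G'$, of rank $s$. Let $D=\sum y_i$, and let $D'\leq D$ consist of the marked points. By (\ref{neg}) the subbundle $G'$ is unique, so it varies algebraically over an open subset of $\cH_y$. It lifts $C$ to a curve in the Grassmann bundle of $G$, and these lifts pass through fixed points over $D'$. The differential is therefore a map
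$$M_{N(-D)}\longrightarrow\sHom(G',G|_C/G')(-D').$$
It vanishes by Butler's theorem and (\ref{neg}). Hence $G'$ comes generically from a saturated subsheaf $\mathcal G\subseteq G$.

Let $\nu$ be the sum of the multiplicities at the points $y_i$ of the map $\det\mathcal G\to\bigwedge^sG$. A general $C\in\cH_y$ has general tangent directions at the $y_i$ and meets no other zero of this map. So the excess of $G'$ is $\xi\cdot m\beta+\nu$, where $\xi=c_1(\mathcal G)-\frac s{\rk G}c_1(G)$.

For the same reason, $\xi\cdot[\Gamma]+\nu$ is the excess of a subbundle of $G|_\Gamma$, for a general $\Gamma$ through the $y_i$. It is therefore bounded above independently of $m$ and of $\mathcal G$. Since $G$ is $\beta$-stable and $\beta$ is rational, $\xi\cdot\beta\leq-\epsilon$ for a fixed $\epsilon>0$. By openness of stability there is a fixed $m'$ with $\xi\cdot(m'\beta-[\Gamma])\leq0$. Adding these inequalities, we find that the excess of $G'$ is at most $-\epsilon(m-m')+O(1)$. This is less than $-\delta$ for large $m$, which proves the Claim.

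The markings form a variety of dimension at most $d_0$. By the Claim and a dimension count, $d_0+1$ general curves of $\cH_y$ never carry large subbundles with a common marking.
\vskip 4pt

\noindent{\sl Step 3: gluing.} Take general $C_1,\dots,C_k\in\cH_y$. For each $i$ take a copy $R_i$ of $\PP^1$, and attach every $C_j$ to it at the point $y_i\in C_j$. We obtain a nodal curve $X$ of genus $g_0$ independent of $m$, and a stable map $f:X\to Y$ of class $km\beta$ which contracts the $R_i$. For large $m$ we have $H^1(f^*T_Y)=0$, so $f$ can be smoothed. By Proposition \ref{limit} the minimal slope of $T_Y$ on a general smoothing is large. So a general smoothing is an embedded curve $B$ with $2$-flexible normal bundle, and the assertion about tangency in (a) follows.

Suppose that $G|_B$ has a subbundle of positive excess, and let $G'_j\subseteq G|_{C_j}$ be its limits. If the fibres of the $G'_j$ at $y_i$ are not all equal, then either the limit on $R_i$ has negative degree or two limits differ at a node on $R_i$. By Proposition \ref{limit} the number of such $i$ is less than the total excess of the $G_j'$, which is positive and at most $k\delta$. Hence the $G'_j$ have a common marking, and at most $d_0$ of them are large. Their total excess is then at most $d_0\delta-(d_0+1)\delta<0$, a contradiction. This proves (a).

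Finally, (b) is equivalent to upper bounds, linear in $m$ up to $O(1)$, for the degrees of the subbundles of the conormal bundle. A subbundle of $N_B^\vee\subseteq\Omega_Y|_B$ has limits contained in $N_{C_j}^\vee$ on the $C_j$, and limits of degree at most $0$ on the $R_i$. So (b) for $B$, with $km$ in place of $m$, follows from Step 1 and Proposition \ref{limit}.\eop

\section{Existence of regular components of $\cM_g(Y,\beta)$}

We call a triple $v=(\beta,\gamma,\tau)$, with $\beta\in\Pos(Y)$ and real $\gamma,\tau\geq0$, {\sl admissible} if $\kappa(\beta,\gamma+\tau)\leq3\gamma+\tau$. Put $\theta=\gamma+\tau$. By (\ref{kappa}), admissibility means that for every torsion-free quotient $Q$ of $T_Y$,
\begin{equation}\label{adm}
(\rk Q-1)\,\theta-c_1(Q)\cdot\beta\leq2\gamma.
\end{equation}
We fix a norm on $N_1(Y)_{\mathbb R}$ and use the maximum norm on tuples. The main step is to follow each rational admissible ray with bounded error, including the rays on which equality holds in (\ref{adm}).

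\begin{prop}\label{ray}
Let $v=(\beta,\gamma,\tau)$ be rational and admissible. There is a constant $b$ such that for every real $x\geq0$ there are an immersion $f:C\to Y$ of a smooth curve and an effective divisor $D$ on $C$, with $N_f(-D)$ $3$-flexible and
$$\bigl\|(f_*[C],g(C),\deg D)-xv\bigr\|\leq b,\qquad h^1(C,f^*T_Y)\leq x\,\kappa(\beta,\gamma)+b.$$
\end{prop}
\pf Let $B$ be the curve of class $m\beta$ given by Proposition \ref{seed}. If $\gamma=0$, admissibility forces $\tau\leq\lambda$. We then take $C=B$ with $m=x+O(1)$, and $D$ of degree $\max(0,\lfloor m\tau\rfloor-b')$ for a large constant $b'$.

Assume from now on that $\gamma>0$. We shall use a single large $m$, chosen so that $m\gamma$, $m\tau$ and all $m\mu_i$ are integers.
\vskip 4pt

\noindent{\sl Step 1: a split model of the normal bundle.} If $\lambda\geq\theta$ put $F=0$. If $\lambda<\theta$, let $F$ be the step of $F_\bullet$ comprising the slopes $\mu_i\geq\theta$. Its corank is at least $2$, since $\mu_{n-1}<\lambda$. In both cases $F|_B$ is a subbundle of $N_B$, with quotient $N''$ of rank $r\geq1$.

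By Riemann--Roch, a bundle of slope $\mu$ on $B$ has a line subbundle of degree at least $\mu-g_0$. Apply this repeatedly to the Harder--Narasimhan quotients of $N''$. We get a filtration of $N''$ with invertible quotients $M_1,\dots,M_r$, whose degrees $a_i$ are within $O(1)$ of the slopes of $N''$. In particular $a_i\geq m\lambda-O(1)$.

We claim that there are integers $b_i$, tending to infinity with $m$, such that
\begin{equation}\label{fill}
a_i+b_i\geq m\theta,\qquad\sum_{i=1}^rb_i=2m\gamma-(2g_0-2).
\end{equation}
If $\lambda\geq\theta$, take the $b_i$ as nearly equal as possible. If $\lambda<\theta$, then $\deg F|_B=m\Pi(n-1-r)$, so Proposition \ref{seed}(b) gives $a_i\leq m\max(\mu_{n-r},\lambda)+O(1)$. Thus $m\theta-a_i\to\infty$. Moreover (\ref{adm}), applied to $Q=T_Y/F$ of rank $r+1$, gives
$$\sum_i(m\theta-a_i)=m\bigl(r\theta-c_1(Q)\cdot\beta\bigr)-(2g_0-2)\leq2m\gamma-(2g_0-2).$$
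The claim follows.

Put $E=F|_B\oplus M_1\oplus\dots\oplus M_r$. Choose an integer $k\geq n^2$ with $(k-1)\lambda>2\gamma$, and a connected \'etale cover $B'\to B$ of degree $k-1$. We now fix $m$ so large that $E$ is $4$-flexible and
$$2g(B')\leq b_i\leq(k-1)a_i\quad\mbox{for all }i.$$
Choose invertible subsheaves $L_i\subseteq M_i|_{B'}$ of degree $b_i$.
\vskip 4pt

\noindent{\sl Step 2: a smooth curve in $\Tot(E)$.} We use Popa's effective form of a theorem of Faltings [Po, Theorem 4.1 and its proof]. Given a semistable bundle $U$ of rank $n$ and degree $0$ on a curve of genus at least $2$, and $k\geq(n+1)^2/4$, there is a bundle $U'$ of rank $k$, necessarily semistable, such that $U\otimes U'$ has no cohomology.

Let $G_j$ be the pullback of $F_j/F_{j-1}$ to $B'$. It is semistable of integral slope, so there is a line bundle $A_j$ with $\deg(G_j\otimes A_j)=0$. Choose a semistable $U_1$ of rank $k$ such that no $G_j\otimes A_j\otimes U_1$ has cohomology, and put $U_i=\cO_{B'}^{\oplus k}$ for $1<i\leq r$.

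The bundle $\mathcal End(U_i)\otimes L_i$ is semistable of slope $b_i$, hence globally generated. Let $\varphi_i$ be a general section, and let $z$ be the tautological section of $L_i$ on $\Tot(L_i)$. Consider the spectral curve $B_i\subseteq\Tot(L_i)$ along which
$$z-\varphi_i:U_i\otimes L_i^{-1}\longrightarrow U_i$$
drops rank (cf. [BNR]). By Bertini's theorem $B_i$ is smooth, and the cokernel is a line bundle $\xi_i$ on $B_i$. The cover $B_i\to B'$ has degree $k$. The direct image of $\xi_i$ is $U_i$, that of $\cO_{B_i}$ is $\bigoplus_{j=0}^{k-1}L_i^{-j}$, and the ramification divisor $R_i$ belongs to the pullback of $L_i^{k-1}$.

A general $\varphi_i$ has distinct eigenvalues at any given point. So we may assume that the branch loci are pairwise disjoint, and avoid the zeros of the maps $L_i\to M_i|_{B'}$. Then
$$Z=B_1\times_{B'}\dots\times_{B'}B_r$$
is smooth. It is connected because the $L_i$ have positive degree. The map $\psi:Z\to B$ has degree $e=(k-1)k^r$, and the pullback of $R_i$ to $Z$ has degree $eb_i$. By (\ref{fill}) and the Hurwitz formula,
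\begin{equation}\label{genus}
g(Z)-1=em\gamma,\qquad\psi_*[Z]=em\beta.
\end{equation}

The map $B_i\to\Tot(M_i)$ is an immersion. Indeed, away from $R_i$ the curve is \'etale over $B$, while near $R_i$ the map $\Tot(L_i)\to\Tot(M_i)$ is \'etale. By adjunction its normal bundle is $M_i(R_i)$. These maps and the zero section of $F|_B$ define $h:Z\to\Tot(E)$. Analytically locally, $h$ identifies $Z$ with the scheme-theoretic intersection of the preimages of that zero section and of one branch of each $B_i$. This intersection is smooth of dimension one, hence transversal. So $h$ is an immersion, and
\begin{equation}\label{normal}
N_h=\psi^*F\oplus\bigoplus_{i=1}^r\psi^*M_i(R_i).
\end{equation}

Fix an effective divisor $D_Z$ of degree $em\tau$ on $Z$. We claim that a general $\eta\in\mathrm{Pic}^0(Z)$ satisfies
\begin{equation}\label{generic}
H^1\bigl(N_h(-D_Z)\otimes\eta\bigr)=0,\qquad h^1(\psi^*T_Y\otimes\eta)\leq em\,\kappa(\beta,\gamma).
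\end{equation}
By (\ref{fill}) and (\ref{genus}), each $\psi^*M_i(R_i-D_Z)$ has degree at least $g(Z)-1$, so its general twist is nonspecial. Next, the line bundle $\xi=\xi_1\boxtimes\dots\boxtimes\xi_r$ on $Z$ has direct image $U_1\otimes\dots\otimes U_r$ on $B'$. Hence $G_j|_Z\otimes A_j\otimes\xi$ has no cohomology. Adding or subtracting points and using semicontinuity, we see that the twist of $G_j|_Z$ by a general line bundle of any given degree has $H^0=0$ or $H^1=0$. The slopes of the bundles $G_j|_Z$ are the numbers $em\mu_i$, and those occurring in $\psi^*F$ are at least $em\theta$. Both assertions in (\ref{generic}) now follow from Riemann--Roch.
\vskip 4pt

\noindent{\sl Step 3: cyclic covers.} The set $\Theta\subseteq\mathrm{Pic}^0(Z)$ where (\ref{generic}) fails is a proper closed subset. Choose a torsion point outside $\Theta$, and a closed subgroup $\mathbb T\cong S^1$ of the real torus $\mathrm{Pic}^0(Z)$ containing it. Then $\mathbb T\cap\Theta$ is a proper real analytic subset of a circle, so it is finite.

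For $l\geq1$, the subgroup of order $l$ of $\mathbb T$ defines a connected \'etale cover $Z_l\to Z$. The direct image of $\cO_{Z_l}$ is the direct sum of the elements of this subgroup. Let $h_l:Z_l\to\Tot(E)$ be the induced immersion, and let $D_l$ be the pullback of $D_Z$. There is a constant $b_0$, {\sl independent of $l$}, such that
$$h^1\bigl(N_{h_l}(-D_l)\bigr)\leq b_0,\qquad h^1(T_Y|_{Z_l})\leq lem\,\kappa(\beta,\gamma)+b_0.$$

\noindent{\sl Step 4: return to $Y$.} Since $E$ is $4$-flexible, its sections realize every non-vertical tangent direction at every point of $\Tot(E)$. Each section has normal bundle $E$. Attach $b_0+3n$ sections to $Z_l$, at general points and in general directions. By Propositions \ref{glue} and \ref{poles} we obtain an immersion $f_0:X\to\Tot(E)$ with $N_{f_0}(-D_l)$ $3$-flexible.

There are two smooth families over $\mathbb A^1$ whose total spaces map to $Y$. The first comes from our filtration of $N_B$. Its special fibre is $\Tot(E)$ and its other fibres are $\Tot(N_B)$. The second is the deformation to the normal cone of $B$. Its special fibre is $\Tot(N_B)$ and its other fibres are $Y$. In both families the vector bundles map to $Y$ through $B$.

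As $H^1(N_{f_0})=0$, we can smooth $f_0$ and then carry it to a general fibre of each family in turn, extending $D_l$ along the way. Flexibility is preserved, the class in $Y$ is constant, and $h^1$ of the pullback of $T_Y$ does not increase. The attached sections change the class, the genus and this $h^1$ by amounts bounded independently of $l$. In view of (\ref{genus}), the choice $l=\lfloor x/em\rfloor+1$ gives the required $f:C\to Y$.\eop

We can now prove the results stated in the Introduction.
\vskip 6pt

\noindent{\sl Proof of Theorem 1. } (i) Choose a rational polyhedral cone $\cK'\subseteq\Pos(Y)\cup\{0\}$ containing $\cK\setminus\{0\}$ in its interior. By Section 2, the triples with $\beta\in\cK'$ and $\gamma,\tau\geq0$ that satisfy (\ref{adm}) form a rational polyhedral cone $\Sigma$. Taking $Q=T_Y$ gives $(n-3)\gamma+(n-1)\tau\leq-K_Y\cdot\beta$. As $n\geq4$, every nonzero point of $\Sigma$ has $\beta\neq0$, and is therefore admissible.

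Subdivide $\Sigma$ into finitely many rational simplicial cones on each of which $\kappa(\beta,\gamma)$ is linear, and apply Proposition \ref{ray} to their edges. We obtain a constant $b$ with the following property. For each $v=(\beta',\gamma,\tau)\in\Sigma$ there are at most $\dim\Sigma$ immersions $f_j:C_j\to Y$ and divisors $D_j$, with $N_{f_j}(-D_j)$ $3$-flexible and
$$\Bigl\|v-\sum_j(f_{j*}[C_j],g(C_j),\deg D_j)\Bigr\|\leq b,\qquad\sum_jh^1(f_j^*T_Y)\leq\kappa(\beta',\gamma)+b.$$
Let $S$ be the finite set of elements of $\Lambda\oplus\mathbb Z$ of norm at most $b$. Let $w=(\beta_w,g_w)$ be given by Proposition \ref{finite}.

Now suppose that $\beta,g,t$ satisfy the hypotheses with $c$ large. Inequality (\ref{main}) implies $-K_Y\cdot\beta\geq c$, so $\beta-\beta_w\in\cK'$. Since $\kappa$ is Lipschitz,
$$v=(\beta-\beta_w,\ g-g_w,\ t+b)$$
lies in $\Sigma$. For the corresponding curves we have $\sum\deg D_j\geq t$, and $(\beta,g)-\sum(f_{j*}[C_j],g(C_j))$ lies in $w+S$. This pair is thus the class and genus of a curve $C_0$ with $2$-flexible normal bundle, taken from one of finitely many families.

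After deforming all these curves, we can attach each $C_j$ to $C_0$ at one general point, with distinct tangent directions. The result is an immersion of class $\beta$ and genus $g$. By Proposition \ref{glue}, its normal bundle twisted by $-\sum D_j$ is $2$-flexible. A general deformation is therefore an embedding $f:C\to Y$ of a smooth curve such that
\begin{equation}\label{flex}
N_f(-D)\mbox{ is $2$-flexible for a general effective divisor $D$ of degree $t$.}
\end{equation}
So $f$ lies on a regular covering component $V$ whose curves pass through $t$ general points.

Each node adds at most $n$ to $h^1$ of the pullback of $T_Y$. By semicontinuity, $h^1(f^*T_Y)\leq\kappa(\beta,g-1)+c$ if $c$ is large. At a general point of any regular component we have the exact sequence
\begin{equation}\label{ks}
0\to H^0(f^*T_Y)\to H^0(N_f)\stackrel{d\pi}\longrightarrow H^1(T_C)\to H^1(f^*T_Y)\to0.
\end{equation}
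By generic smoothness $\codim\pi(V)=h^1(f^*T_Y)$, which finishes the proof of (i).

(ii) Let $f\in V$ be general, and let $D$ consist of $t$ general points of $C$. Regularity gives $H^1(N_f)=0$, and generic smoothness of the evaluation map then gives $H^1(N_f(-D))=0$. Hence
$$h^1(f^*T_Y(-D))\leq h^1(T_C(-D))=3g-3+t.$$
Let $Q=T_Y/F$ attain the maximum in (\ref{kappa}) for $\theta=g-1+t$. Since $V$ is covering, the map $\det F\to\bigwedge^{\rk F}T_Y$ does not vanish identically on $C$. So $f^*T_Y$ has a quotient of rank $\rk Q$ and degree at most $c_1(Q)\cdot\beta$. Riemann--Roch gives $h^1(f^*T_Y(-D))\geq\kappa(\beta,g-1+t)$, which proves the first inequality. The same estimate with $t=0$, together with (\ref{ks}), proves the second.\eop

\noindent{\sl Proof of Theorem 2. } Let $c_1$ be a positive integer that serves as the constant of Theorem 1 for a slightly larger cone. In each case we take a general curve $C$ supplied by that theorem and attach to it a configuration of fixed class and genus. If $c$ is large, the invariants of $C$ can be chosen so that the union has class $\beta$ and genus $g$, and so that the slopes of $[C]$ are all at least $g(C)-1$ in case (i), and all at most $g(C)-1$ in case (ii).

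(i) Here $\kappa=0$, so $h^1(T_Y|_C)\leq c_1$. Thus $H^1(T_Y|_C(p_1+\dots+p_{c_1}))=0$ for general points $p_i$. At each $p_i$ attach a smooth rational curve $R_i$ from a fixed family with $\mu_{\min}(T_Y|_{R_i})\geq2$. The union has $2$-flexible normal bundle by Proposition \ref{glue}.

Consider a one-parameter smoothing, with local equation $xy=s^{j_i}$ at $p_i$. The Cartier divisor $\sum j_iR_i$ defines a line bundle which is trivial on the general fibre, restricts to $\cO_C(\sum p_i)$ on $C$, and has degree $-1$ on each $R_i$. The twist of $T_Y$ by this line bundle has no $H^1$ on the special fibre. Hence $H^1(f^*T_Y)=0$ on the general fibre, and $V$ dominates $\cM_g$ by (\ref{ks}). This is the expected number of moduli, because $\chi-(3g-3)=\sum(\mu_i-g+1)$ exceeds $\dim\mathrm{Aut}(Y)$ for large $c$.

(ii) When $\mu_1\leq g-1$ we have $\kappa(\beta,g-1)=-\chi(f^*T_Y)$. So in this range the curves of Theorem 1 satisfy $h^0(f^*T_Y)\leq c_1$, and no nonzero section of $f^*T_Y$ vanishes at $c_1$ general points. This applies to $C$.

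We may assume that some pair $(\beta',g')$ with $\beta'\in\cK$ algebraic has $\mu_1(\beta')\leq g'-1$ and $\kappa(\beta',g'-1)<3g'-3$, for otherwise there is nothing to prove. Fix one, multiply $(\beta',g'-1)$ by a large integer, and apply Theorem 1 with $t=c_1+1$. We get a fixed family of curves $B$ satisfying (\ref{flex}) for this $t$, with $h^0(T_Y|_B)\leq c_1$.

Let $\Gamma$ be a general complete intersection curve of fixed large degree. It can be passed through $c_1$ general points, and $H^0(T_Y)\cong H^0(T_Y|_\Gamma)$ by the Koszul complex and Serre vanishing. Fix $u\geq\max(c_1,h^1(N_\Gamma)+2n)$. Attach curves $B_1,\dots,B_u$ of our family to $\Gamma$, each at $c_1$ general points. Attach each of $B_1,\dots,B_{c_1}$ also to $C$, at one general point. By (\ref{flex}) this is possible, with each $B_j$ a general pointed curve of the family, having a general tangent direction at its first point on $\Gamma$. By Propositions \ref{poles} and \ref{glue}, with the components in the order $C,\Gamma,B_1,\dots,B_u$, the resulting immersion $f_0:X\to Y$ has $2$-flexible normal bundle.

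A section of $f_0^*T_Y$ agrees on $\Gamma$ with a unique vector field on $Y$. The difference vanishes at $c_1$ general points of each $B_j$, hence on each $B_j$. It then vanishes at $c_1$ general points of $C$, hence on $C$. Thus $H^0(T_Y)\to H^0(f_0^*T_Y)$ is bijective, and this persists on a general smoothing. By (\ref{ks}), $\dim\pi(V)=\chi(g,Y,\beta)-\dim\mathrm{Aut}(Y)$.\eop

\noindent{\sl Proof of Theorem 3. } Let $Y=\prod\PP^{r_i}$ and $\beta=(d_1,\dots,d_s)$. The pullback of $T_{\PP^{r_i}}$ is an irreducible homogeneous bundle, hence semistable. Its slope $\sigma_i=(r_i+1)d_i/r_i$ satisfies
$$r_i(g-1-\sigma_i)=-\rho_i-r_i(r_i+2).$$
For large $c$ we have $\epsilon g\leq d_i\leq g$, so $\beta$ lies in the cone over a fixed compact subset of $\Pos(Y)$, and Theorem 2(ii) applies. Let $f=(f_1,\dots,f_s)$ be a general point of the component constructed there. Then $H^0(T_{\PP^{r_i}})\cong H^0(f_i^*T_{\PP^{r_i}})$ for each $i$. Injectivity shows that $f_i$ is nondegenerate. Surjectivity and the Euler sequence show that its linear series is complete. Since $N_f$ is $2$-flexible, $f_i$ is an embedding when $r_i\geq3$.

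The sheaf $N_{f_i}$ is a quotient of $N_f$, so $f_i$ is unobstructed. By (\ref{ks}), its deformations modulo $PGL(r_i+1)$ form a smooth germ immersed in the deformation space of $C$. The normal space of this germ is $H^1(f_i^*T_{\PP^{r_i}})$, of dimension $-\rho_i$. Finally $H^1(T_C)$ surjects onto $H^1(f^*T_Y)=\bigoplus_iH^1(f_i^*T_{\PP^{r_i}})$, which is the asserted transversality.\eop

\noindent\textbf{Remark.} Put $\gamma=-K_Y\cdot\beta/(n-3)$, the value of $g-1$ at which $\chi$ vanishes. Then $\kappa(\beta,\gamma)\geq3\gamma$, with equality exactly when $\mu_1(\beta)\leq\gamma$. So for the large multiples of $\beta$, regular covering components exist all the way down to bounded expected dimension if and only if
$$\mu_1(\beta)\leq\frac{n}{n-3}\cdot\frac{-K_Y\cdot\beta}{n}.$$
This is a weak form of semistability of $T_Y$. Our constant $c$ is not explicit, and the method says nothing about the bounded strip between the two halves of Theorem 1. Suppose that $T_Y$ is $\beta$-stable and that $g$ and $\beta$ are large. Is $\chi(g,Y,\beta)\geq\dim\mathrm{Aut}(Y)$ then enough for the existence of a regular component?

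\end{document}
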